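\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Exact tricritical scaling in an undirected model\\ of lattice vesicles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We solve a model of vesicles on the honeycomb lattice which has positive weights, the full symmetry of the lattice, and no directedness or convexity constraint. It arises from self-avoiding polygons by letting distant parts of the vesicle overlap. We find its perimeter generating function, its connective constant $(5/6-\sqrt3/\pi)^{-1/2}$, and its tricritical scaling function $\int_0^\infty(\sigma+v-\ln v)^{-2}dv$, which lies outside the Airy hierarchy. At perimeter $2n$ the area is of order $n\ln^2n$ and has Gumbel fluctuations. The proof reduces the model to a forced Benjamin--Ono equation whose scattering data can be computed exactly.
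\end{abstract}

\section{Introduction}

A vesicle is a closed membrane whose shape responds to the pressure difference across it. In the standard planar model \cite{LSF,FGW}, the membrane is a self-avoiding polygon (SAP) on a lattice, with one fugacity for the perimeter and one for the area. The deflated and inflated regimes meet at a tricritical point, and the central problem is to find the scaling function there.

Richard, Guttmann and Jensen \cite{RGJ} conjectured that for rooted SAP this function is $\mathrm{Ai}'/\mathrm{Ai}$, and Cardy \cite{Cardy} predicted a hierarchy of higher-order analogues. Airy scaling is a theorem for staircase polygons \cite{Prellberg}. Haug, Olde Daalhuis and Prellberg \cite{HOP} realised the next member of the hierarchy in deformed Dyck paths, at a negative value of one weight, and all orders were reached in \cite{HP}. These models are directed: they have a preferred axis and exclude overhangs. To our knowledge, no tricritical scaling function has been derived for a lattice polygon model whose boundary may turn freely.

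We derive one here. We keep all overhangs, and we require that the membrane bound a disc which is \emph{locally} embedded in the lattice. Only the overlap of distant parts is no longer forbidden. On the honeycomb lattice such discs are known in chemistry as fusenes. The model has a tricritical point at positive weights and belongs to a new universality class. In particular, our results do not decide the conjecture for SAP.

Fusenes without inner vertices were counted by Harary and Read \cite{HR}, and general ones have been enumerated by computer \cite{BCH}. Ferrari \cite{Ferrari} proposed self-overlapping polygons, weighted by perimeter and area, as the lattice definition of flat Jackiw--Teitelboim gravity, and posed the problem of their continuum limit. The closest exact results are due to Budd \cite{Budd}, who counted the combinatorial types of rectilinear flat discs by their corners, using a bijection with maps enumerated in \cite{BME}. A factor $\ln^{-2}n$ like ours occurs there. In lectures, Budd has also treated flat discs with prescribed generic sides, which he relates to half-plane excursions by horizontal slicing and whose area is of order $n\ln n$. Our slicing is in the same spirit. We are not aware of an earlier determination of the scaling function or the area law for any such model. In Section \ref{sec:BO} we borrow the treatment of the Benjamin--Ono equation as a half-plane problem from Amick and Toland \cite{AT}, and the continuation argument from the Landau--Zener problem.

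Section \ref{sec:model} defines the model and derives a functional equation, which is solved at zero pressure in Section \ref{sec:q1}. The main result is stated in Section \ref{sec:result} and proved in the remaining sections. We approximate the solution uniformly near the tricritical point in Section \ref{sec:uniform}, and take its scaling limit in Section \ref{sec:limit}. The limiting equation is solved in Section \ref{sec:BO}, and Section \ref{sec:asy} returns to the generating function.

\section{The model}\label{sec:model}

\begin{definition}
A fusene is a closed topological disc made of finitely many regular hexagons, glued edge to edge, such that every inner vertex lies in three hexagons and every boundary vertex lies in one (a convex vertex) or two (a reflex vertex). Its area is the number of hexagons.
\end{definition}

Placing one hexagon on the honeycomb lattice determines a locally injective map of the whole fusene to the lattice. We count fusenes together with this map, up to translation. Those with an injective map are exactly the SAP. An automorphism compatible with the map has a fixed point and is therefore trivial, so no symmetry factors arise. A fusene of perimeter $2n$ has $n+3$ convex and $n-3$ reflex vertices. We study
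\begin{equation}
P(y,q)=\sum_np_n(q)\,y^n=qy^3+3q^2y^5+2q^3y^6+\cdots,
\end{equation}
where $p_n(q)$ is the sum of $q^{\rm area}$ over fusenes of perimeter $2n$.

For functions of $k\in\mathbb R/2\pi\mathbb Z$, let $\av\cdot$ be the mean, and define $|D|e^{imk}=|m|e^{imk}$ and $\Pi=q^{|D|/2}$. For $0<q<1$, the operator $\Pi$ is convolution with a Poisson kernel. With $b=2+2\cos k$, the equation
\begin{equation}\label{eq:fe}
e^{-\varphi}+t^2\,\Pi\big(b\,e^{\Pi\varphi}\big)=1-2t\cos k
\end{equation}
determines a unique power series $\varphi=2t\cos k+\cdots$ in $t$. Put $\eta(t)=\av{\varphi\cos k}=t+\cdots$.

\begin{proposition}\label{prop:fe}
Let $V=1+(3y^2-2y^3-y^3P)/q$, and define $t$ as a series in $y$ by $\eta(t)=y/\sqrt q$. Then
\begin{equation}\label{eq:V}
V=e^{\av\varphi}\qquad\text{and}\qquad\frac{dV}{d\eta}=6tV .
\end{equation}
\end{proposition}

\begin{proof}
Draw the hexagons with two vertical sides. A \emph{row} is a maximal chain of hexagons joined along vertical edges. A \emph{zigzag} is a component of the graph of non-vertical edges. By local injectivity, rows and zigzags are embedded in the lattice. Each row joins two zigzags, and the resulting incidence graph is homotopy equivalent to the disc, so it is a tree.

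List the lattice cells along a zigzag from left to right; they lie alternately above and below it. The occupied cells form a \emph{pattern}: a finite non-empty set with no two consecutive empty cells between its ends. Its runs on either side are the adjacent rows. Conversely, any tree of patterns glued along rows of equal length is a fusene, since the three cells at each vertex are governed by a single pattern. A row of length $w$ has weight $yq^w$. A pattern with $j$ empty cells between its ends has $2j+2$ boundary edges, hence weight $y^{j+1}$.

Let $S$ be the generating function of patterns, with an extra weight $f_w^+$ or $f_w^-$ for each run of length $w$ above or below. We also give a weight $f_0^\pm$ to each pair of adjacent empty cells on one side which both touch an occupied cell on the other side. From now on $S$ and its derivatives are evaluated at $f_0^\pm=f_0=1$ and $f_w^\pm=f_w$, where $f_w=\mathcal O(y^w)$ is the weight of a row together with everything attached through its top. Then
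\begin{equation}\label{eq:fw}
f_w=yq^w\,\partial S/\partial f_w^-\qquad(w\ge1).
\end{equation}
The series $S$ counts fusenes with a marked zigzag, and $T=\sum_{w\ge1}f_w^2/(yq^w)$ counts those with a marked row. Hence $P=S-T$. By rotational symmetry, fusenes of given area and perimeter $2n$ have on average $n/3$ rows, and $(n+3)/6$ convex vertices pointing straight down. Therefore
\begin{equation}\label{eq:sym}
S=P+\tfrac13y\,\partial_yP,\qquad\partial S/\partial f_0^-=S/2 .
\end{equation}

Now consider arbitrary fillings of the cells from one empty edge (an edge between two empty cells) to a later or equal one. Give weight $y$ to every empty cell but the first two, and $f_w^\pm$ to every run of length $w\ge0$ between successive empty cells on one side. The two sides are then independent. Put
\[
F_\pm(z)=1-y\sum_{w\ge0}f_w^\pm z^{w+1},\qquad N_m=[z^m]\frac1{F_+(z)F_-(1/z)} .
\]
Sorted by the slopes of the two end edges, the fillings have total weight $\mathcal N=\left(\begin{smallmatrix}N_0&N_1\\N_{-1}&N_0\end{smallmatrix}\right)$. Between successive empty edges lies either a pattern or nothing. Cutting at all empty edges thus gives
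\begin{equation}\label{eq:ren}
y(S+f_0^++f_0^-)=2-(1,1)\,\mathcal N^{-1}(1,1)^{\mathsf T}.
\end{equation}
At the point of evaluation write $F=F_\pm(z)$, $\bar F=F_\pm(1/z)$, $z=e^{ik}$ and $N=N_0+N_1$. There $(1,1)$ is an eigenvector of $\mathcal N$, so Eq.~\eqref{eq:ren} and its derivatives read
\begin{equation}\label{eq:N}
\frac1N=1-y-\frac{yS}2,\qquad\frac{\partial S}{\partial f_w^-}+\delta_{w,0}=\frac1{N^2}[z^{w+1}]\frac b{F\bar F^2}.
\end{equation}
By Eqs.~\eqref{eq:fw}, \eqref{eq:sym} and \eqref{eq:N}, the series $F(z/q)+y^2b/(qN^2F\bar F^2)$ contains no power of $z$ above the first, and the coefficient of $z$ is $-y/(qN)$. Both facts survive multiplication by $\bar F$. Let $\Psi(z)=F(z/\sqrt q)\,F(1/(z\sqrt q))$, so that $F(z/q)\bar F=\Psi(z/\sqrt q)$. Using the symmetry $z\leftrightarrow1/z$, we obtain
\begin{equation}\label{eq:Psi}
\Pi^{-1}\Psi+\frac{y^2}{qN^2}\,\frac b{F\bar F}=V-\frac{2y}{qN}\cos k .
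\end{equation}
Indeed, the constant term on the left is $1+(y^2+y^3T+2y^2/N)/q=V$.

Set $\varphi=\ln(V/\Psi)$ and $t=y/(\sqrt q\,NV)$. Then $\Pi\varphi=\ln(V/F\bar F)$, and applying $V^{-1}\Pi$ to Eq.~\eqref{eq:Psi} gives Eq.~\eqref{eq:fe}. The first two Fourier coefficients of $\varphi$ are $\ln V$ and $y/\sqrt q$. Finally, $q\,\partial_yV=6y/N$ by Eqs.~\eqref{eq:sym} and \eqref{eq:N}.
\end{proof}

\section{Solution of the functional equation for $q=1$}\label{sec:q1}

We mark the case $q=1$ by a superscript $0$ and call its parameter $\tau$. Let $K=2\cos k+2\cos l+2\cos(k-l)$, which has range $[-3,6]$. Its moments $a_j=\av{K^j}$, averaged over both angles, count closed walks on the triangular lattice. Put $\Omega=\mathbb C\setminus\big((-\infty,-\frac13]\cup[\frac16,\infty)\big)$.

Eq.~\eqref{eq:fe} is now a quadratic equation with roots $Y=e^{-\varphi^0}$ and $Z=\tau^2b/Y$. We have $1-\tau K=Y(1-\zeta e^{il'})(1-\zeta e^{-il'})$, where $l'=l-k/2$ and $\zeta^2=Z/Y$. Hence $\varphi^0$ is the mean of $-\ln(1-\tau K)$ over $l$. It is analytic in $\Omega$, and $|Z|<|Y|$ there. By the symmetry of $K$,
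\begin{equation}\label{eq:q1}
\eta^0=-\tfrac16\av{K\ln(1-\tau K)}=\sum_{j\ge1}\frac{a_{j+1}}{6j}\tau^j,\qquad V=\exp\sum_{j\ge1}\frac{a_j}j\tau^j .
\end{equation}
With $y=\eta^0(\tau)$, this determines $P(y,1)$. The derivative $\eta^0_\tau=\frac16\av{K^2/(1-\tau K)}$ has no zero in $\Omega$: it is positive for real $\tau$, and otherwise $\Imag(\tau\eta_\tau^0)\ne0$.

At $\tau=\frac16$ we have $3Y=1+v+\sqrt{v(3+v)}$ with $v=\sin^2(k/2)$. An integration by parts gives the critical fugacity
\begin{equation}
y_c=\eta^0(\tfrac16)=\frac1\pi\int_0^1\bigg(\frac{3-v}{\sqrt{(1-v)(3+v)}}-\sqrt{\frac v{1-v}}\bigg)dv=\frac56-\frac{\sqrt3}\pi\approx0.2820 .
\end{equation}
Let $V_c\approx1.193$ be the corresponding value of $V$.

Near the critical point write $\tau=(1-\delta)/6$, with $|\arg\delta|\le3\pi/4$ and $\rho=|\delta|\le\rho_0$ small. For $|k|\le\pi$ define
\[
\omega=\big(2\cosh\sqrt\rho-2\cos k\big)^{1/2}\asymp(k^2+\rho)^{1/2},\quad\Delta=Y-Z,\quad\beta=2\cos k+2Z/\tau .
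\]
From $\Delta^2=(1-2\tau\cos k)^2-4\tau^2b$ we obtain
\begin{equation}\label{eq:loc}
\Delta^2=\tfrac13(k^2+4\delta)+\mathcal O(\omega^4),\qquad Y,Z=\tfrac13\pm\tfrac12\Delta+\mathcal O(\omega^2),
\end{equation}
where each $k$-derivative costs at most a factor $1/\omega$. Together with the above formula for $Y$ at $\tau=\frac16$, this shows that for some $c>0$,
\begin{equation}\label{eq:YZ}
|\Delta|\asymp\omega,\qquad|Z|\le2|\tau|,\qquad|Y|\ge2|\tau|(1+c\omega).
\end{equation}
Moreover $\beta=6+\mathcal O(\omega)$ and $\varphi^0_\tau=\beta/\Delta$, so that as $\delta\to0$,
\begin{equation}\label{eq:log}
\eta^0_\tau=\frac{3\sqrt3}\pi\ln\frac1\delta+\text{const}+o(1).
\end{equation}

\begin{lemma}\label{lem:disc}
For $q=1$, the series $P$ and $S$ converge on $|y|\le y_c$, and $V\ne0$ there. The function $\tau(y)$ maps this disc, with $y_c$ removed, into $\Omega$.
\end{lemma}

\begin{proof}
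The inverse of $\eta^0$ is analytic along $[0,y_c)$, and $V$ and $\tau$ have finite limits at $y_c$. Convergence follows from Pringsheim's theorem. Since $V_c\ge1$, we have $y_c^3P(y_c,1)\le3y_c^2-2y_c^3$, and so $|V-1|\le6y_c^2<1$ on the disc.

From $1/\tau=NV/y$ we get $1/\tau=1/y+\mathcal B(y)$, where
\[
\mathcal B=2y+N(1+y+y^2T+S/2)=1+4y+\cdots
\]
has non-negative coefficients. It converges at $y_c$, because $1/N=\tau V/y>0$ on $(0,y_c]$. For non-real $y$ with $|y|=v$, it follows that
\[
\Imag(1/\tau)/\Imag y<-v^{-2}+\mathcal B'(v)=(1/\tau)'(v)\le0,
\]
so $\tau$ is not real. For $y=-v<0$ we have $1/\tau\le-1/v-8v+\mathcal B(v)\le-4\sqrt2+6-1/y_c<-3$.
\end{proof}

\begin{proposition}\label{prop:count}
With $A_0=2\pi V_c/(\sqrt3\,y_c)$, the number of fusenes of perimeter $2n$ satisfies
\[
p_n(1)\sim A_0\,y_c^{-n}\,n^{-3}(\ln n)^{-2}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:disc} and $\eta_\tau^0\ne0$, the functions $\tau$ and $V$ continue analytically across $|y|=y_c$ except at $y_c$. By Eq.~\eqref{eq:log}, they also continue to the sector $|\arg(y_c-y)|<2\pi/3$ near $y_c$. There Eq.~\eqref{eq:V} gives
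\[
-V'''\sim\frac{6V_c\,\eta^0_{\tau\tau}}{(\eta^0_\tau)^3}\sim\frac{A_0}{(1-y/y_c)\ln^2(1-y/y_c)} .
\]
The claim follows by singularity analysis \cite{FO}.
\end{proof}

The connective constant is thus $y_c^{-1/2}\approx1.883$, compared with $(2+\sqrt2)^{1/2}\approx1.848$ for SAP \cite{DCS}.

\section{The main result}\label{sec:result}

Let $\kappa=1/(4\pi^2y_c)$, and define for $\Real\sigma>-1$
\begin{equation}\label{eq:Phi}
\Phi(\sigma)=\int_0^\infty\frac{dv}{(\sigma+v-\ln v)^2}=\int_0^\infty e^{-\sigma\lambda}\,\Gamma(1+\lambda)\,\lambda^{-\lambda}\,d\lambda .
\end{equation}
The second form follows from $X^{-2}=\int_0^\infty\lambda e^{-\lambda X}d\lambda$. The first continues $\Phi$ to $\mathbb C\setminus(-\infty,-1]$.

\begin{theorem}\label{thm:main}
There are real constants $B$ and $\sigma_0$ such that the following holds as $q=e^{-\epsilon}\to1^-$, where $\ell=\ln(1/\epsilon)$.
\begin{enumerate}
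\item[(i)] If $\Real\sigma>\sigma_0$ and $y=y_c\exp\big(\kappa\epsilon\ell(\ell/2+B-\sigma)\big)$, then
\[
\kappa\epsilon\ell^3\,(y\partial_y)^3P(y,q)\longrightarrow A_0\,\Phi(\sigma).
\]
\item[(ii)] If $n\to\infty$ in such a way that $\lambda=\kappa n\epsilon\ell$ has a limit in $(0,\infty)$, then
\[
p_n(q)\sim p_n(1)\,\Gamma(1+\lambda)\,\lambda^{-\lambda}\,e^{-\lambda(\ell/2+B)} .
\]
\item[(iii)] The radius of convergence $y_c(q)$ of $P(\cdot,q)$ satisfies $y_c(q)-y_c\sim\epsilon\ell^2/(8\pi^2)$.
\end{enumerate}
Moreover, the area $\mathcal A_n$ of a uniformly chosen fusene of perimeter $2n$ satisfies, for all real $x$ as $n\to\infty$,
\begin{equation}\label{eq:Gumbel}
\mathbb P\Big(\frac{\mathcal A_n}{\kappa n\ln n}-\tfrac12\ln n-\ln\ln n-\ln\kappa-B\le x\Big)\longrightarrow\exp(-e^{-x}).
\end{equation}
\end{theorem}

Part (ii) covers the whole crossover from zero pressure to strong deflation. The function $\Phi$ diverges like $(\sigma+1)^{-3/2}$ at $\sigma=-1$, which is the singularity expected of tree-like deflated vesicles. We do not prove that (i) extends all the way to this point, and we do not evaluate $B$. Table \ref{tab} compares the model with the known ones.

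\begin{table}[h]
\centering
\begin{tabular}{lcccc}
&$p_n(1)\,y_c^n$&area&$y_c(q)-y_c$&area law\\\hline\hline
staircase polygons&$n^{-3/2}$&$n^{3/2}$&$\epsilon^{2/3}$&Airy\\
SAP (predicted)&$n^{-5/2}$&$n^{3/2}$&$\epsilon^{2/3}$&Airy\\
fusenes&$n^{-3}\ln^{-2}n$&$n\ln^2n$&$\epsilon\ln^2\epsilon$&Gumbel\\\hline\hline
\end{tabular}
\caption{Tricritical behaviour of three vesicle models, up to constant factors.}\label{tab}
\end{table}

\section{Uniform approximation of $\varphi$}\label{sec:uniform}

Put $\hbar=2\epsilon/\sqrt3$ and $s=4\delta/\hbar$, and consider the sector
\[
\mathcal D=\{\delta:\ |\arg\delta|<3\pi/4,\ M\hbar<|\delta|<\rho_0\}.
\]
The constant $M\ge1$ is fixed below, and the constants $c,C$ in this section do not depend on it. We write $\|\cdot\|$ for the supremum norm in $k$.

We compare $\varphi$ at $t=\tau+d$ with $\varphi^0$ at $\tau$, where $d=\mathcal O(\epsilon\ell)$ is a shift depending only on $\epsilon$. With $\tilde Z=t^2be^{\Pi\varphi^0}$, the error made by $\varphi^0$ in Eq.~\eqref{eq:fe} is
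\[
R=2d\cos k+\Pi\tilde Z-Z .
\]
To describe it we need the regularised value of $|D|\sqrt{x^2+s}$ on the real line,
\begin{align}
h(x;s)&=\lim_{L\to\infty}\Big(\frac1\pi\,\mathrm{pv}\!\int_{-L}^L\frac{\xi\,d\xi}{(x-\xi)\sqrt{\xi^2+s}}+\frac2\pi\ln L\Big)\nonumber\\
&=\frac2\pi\frac x{\sqrt{x^2+s}}\operatorname{arsinh}\frac x{\sqrt s}+\frac1\pi\ln\frac s4 .\label{eq:h}
\end{align}
It satisfies $h(x;s)=\frac2\pi\ln|x|+\mathcal O(x^{-2}\ln|x|)$ for large $x$, and $h(k;4\delta)=h(k/\sqrt\hbar;s)+\frac1\pi\ln\hbar$.

\begin{lemma}\label{lem:R}
There is a real constant $r_0$ such that for $d=\frac\hbar{24}\big(\frac1\pi\ln\frac1\hbar-r_0\big)$ and $\delta\in\mathcal D$,
\begin{equation}\label{eq:R}
R=\frac\hbar4\Big(h(k/\sqrt\hbar;s)+r(k,\delta)\Big)+d\,(\beta-6)+\mathcal O(\epsilon^{3/2}),
\end{equation}
where $r$ is bounded and tends to $0$ as $(k,\delta)\to0$. In particular, $|R|\le C\hbar^{3/4}\omega^{1/2}$ and $\|R\|\le C\epsilon\ell$.
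\end{lemma}

\begin{proof}
The Poisson kernel has first absolute moment $\mathcal O(\epsilon\ell)$, and $|D|^2=-\partial_k^2$. Hence
\begin{equation}\label{eq:Pi}
\begin{gathered}
\|\Pi(fg)-f\,\Pi g\|\le C\epsilon\ell\,\|f'\|\,\|g\|,\\
\|(\Pi-1+\tfrac\epsilon2|D|)f\|+\|(\Pi-1)^2f\|\le C\epsilon^2\|f''\|.
\end{gathered}
\end{equation}
The functions $Z$ and $\varphi^0$ have first derivatives $\mathcal O(1)$ and second derivatives $\mathcal O(\epsilon^{-1/2})$. So $\|\tilde Z-Z\|=\mathcal O(\epsilon\ell)$, and
\[
R=d\beta-\tfrac\epsilon2\big(|D|Z+Z|D|\varphi^0\big)+\mathcal O(\epsilon^{3/2}).
\]
Let $\Delta_0=((k^2+4\delta)/3)^{1/2}$. By Eq.~\eqref{eq:loc}, the functions $Z+\frac12\Delta_0$ and $\varphi^0+\frac32\Delta_0$ are bounded in $C^2[-1,1]$ and converge as $\delta\to0$. Also, $|D|f$ is the convolution of $f'$ with $\frac1{2\pi}\cot\frac k2$, which differs from $1/(\pi k)$ by a function that is smooth near $0$. Therefore $|D|Z+Z|D|\varphi^0=-(h(k;4\delta)+r_0+r)/\sqrt3$, with $r_0$ and $r$ as stated. This gives Eq.~\eqref{eq:R}. The bounds follow from $|h(k/\sqrt\hbar;s)|\le C(1+\ln(\omega^2/\hbar))$.
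\end{proof}

\begin{proposition}\label{prop:uniform}
Fix $M$ sufficiently large. As $\epsilon\to0$, the series $\varphi(\tau+d)$ continues analytically to any given compact subset of $\Omega$, and converges there uniformly to $\varphi^0(\tau)$. It also continues to $\delta\in\mathcal D$, where $\chi=\varphi-\varphi^0$ and $\varphi$ satisfy, for $j\ge1$,
\begin{equation}\label{eq:bounds}
|\chi|\le\frac{C\hbar^{3/4}}{\omega^{1/2}},\quad|\varphi_t|\le\frac C\omega,\quad|\varphi_{tt}|\le\frac C{\rho^{1/2}\omega^2},\quad|\partial_k^j\varphi|\le C_j\,\rho^{(1-j)/2}.
\end{equation}
\end{proposition}

\begin{proof}
Eq.~\eqref{eq:fe} is equivalent to
\begin{equation}\label{eq:chi}
Y(1-e^{-\chi})=R+\Pi\big(\tilde Z(e^{\Pi\chi}-1)\big).
\end{equation}
Solving for the $\chi$ on the left, we write this as $\chi=\mathcal T\chi$. On a compact subset of $\Omega$ we have $|Z/Y|\le1-c$ and $R\to0$. So $\mathcal T$ is a contraction of a small ball in the supremum norm.

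In $\mathcal D$ we use weights. Since $\omega^{-2}$ is itself a multiple of a Poisson kernel, $\Pi\omega^{-2}\le(1+C\epsilon\rho^{-1/2})\omega^{-2}$. By Jensen's inequality the same bound holds for $\omega^{-\gamma}$, $0\le\gamma\le2$. Consider the convex set $|\chi|\le C_1\hbar^{3/4}\omega^{-1/2}$, on which $\|\chi\|\le C_1M^{-3/4}\sqrt\rho$. By Eq.~\eqref{eq:YZ}, the derivative of $\mathcal T$ obeys
\[
|\mathcal T'f|\le\frac{1+C(\epsilon\ell+\|\chi\|)}{1+c\omega}\,\Pi^2|f| .
\]
Recall that $\omega\ge\sqrt\rho\ge M\epsilon\rho^{-1/2}$. If $M$ is large in terms of $C_1$, then $\mathcal T'$ is therefore dominated by a positive operator $\mathcal P$ with
\begin{equation}\label{eq:P}
\mathcal P\omega^{-\gamma}\le(1-c\omega)\,\omega^{-\gamma}\qquad(0\le\gamma\le2).
\end{equation}
Since $|\mathcal T0|\le C\hbar^{3/4}\omega^{1/2}$, the choice $C_1=C/c$ makes $\mathcal T$ a contraction of our set, in the norm $\|\omega^{1/2}\chi\|$.

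In both regions the fixed point is the limit of $\mathcal T^j0$. It is thus analytic in $\tau$, the two constructions agree on overlaps, and near $t=0$ they give the power series. It is smooth in $k$, because $\Pi$ is smoothing.

By Eq.~\eqref{eq:P}, if $f=\mathcal T'f+g$ with $f$ bounded and $|g|\le\omega^{1-\gamma}$, then $|f|\le\omega^{-\gamma}/c$. Every derivative of $\varphi$ satisfies such an equation, obtained by differentiating Eq.~\eqref{eq:fe}. For $\varphi_t$ we have $g=\mathcal O(1)$ and take $\gamma=1$. For $\varphi_{tt}$ we have $g=\mathcal O(\omega^{-2})=\mathcal O(\rho^{-1/2}\omega^{-1})$ and take $\gamma=2$. For $\partial_k\varphi$ we have $g=\mathcal O(\omega)$. For $\partial_k^j\varphi$ with $j\ge2$, induction gives $g=\mathcal O(\rho^{1-j/2})=\mathcal O(\rho^{(1-j)/2}\omega)$. In the last two cases we take $\gamma=0$.
\end{proof}

\section{Scaling limit of the functional equation}\label{sec:limit}

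From now on a dot denotes $\partial_s$. Let
\[
u_\epsilon(x,s)=\frac2{\sqrt{3\hbar}}\big(\ln3-\varphi(\sqrt\hbar\,x)\big),\qquad|s|>4M,\quad|\arg s|<3\pi/4 .
\]

\begin{lemma}\label{lem:limit}
Along a subsequence of any sequence $\epsilon\to0$, $u_\epsilon$ converges locally uniformly to a function $u=\sqrt{x^2+s}+w$, which is even in $x$, holomorphic in $s$, and positive for large real $s$. Locally uniformly in $s$, all $x$-derivatives of $w$ are bounded, and
\begin{equation}\label{eq:decay}
w=\mathcal O(|x|^{-1/2}),\qquad\dot u=\mathcal O(|x|^{-1}),\qquad\ddot u=\mathcal O(x^{-2}).
\end{equation}
With $|D|$ now acting on the real line,
\begin{equation}\label{eq:BO}
u^2+|D|w+h(x;s)=x^2+s .
\end{equation}
Along the subsequence,
\begin{equation}\label{eq:etatt}
\epsilon\,\eta_{tt}\longrightarrow-\frac{216}\pi\int_{\mathbb R}\ddot u\,dx .
\end{equation}
\end{lemma}

\begin{proof}
By Eq.~\eqref{eq:loc}, the rescaled $\varphi^0$ tends to $\sqrt{x^2+s}$. Compactness and the bounds are Eq.~\eqref{eq:bounds} in the new variables. In particular $|w|\le C(x^2+|s|)^{-1/4}$, which gives positivity.

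For fixed $s$ we have $\|\chi\|=\mathcal O(\hbar^{1/2})$, $\|\chi'\|=\mathcal O(1)$ and $\|\chi''\|=\mathcal O(\hbar^{-1/2})$. Expanding Eq.~\eqref{eq:chi} with the help of Eq.~\eqref{eq:Pi} gives
\[
\Delta\chi+\epsilon Z|D|\chi-\tfrac12(Y+Z)\chi^2=R+o(\hbar).
\]
At $k=\sqrt\hbar\,x$ we have $\chi/\sqrt\hbar\to-\frac{\sqrt3}2w$, $\Delta/\sqrt\hbar\to\sqrt{(x^2+s)/3}$ and $R/\hbar\to h/4$. The term with $|D|$ converges because of the uniform $C^2$ bounds. This proves Eq.~\eqref{eq:BO}. Finally $\partial_t=-(24/\hbar)\partial_s$, and Eq.~\eqref{eq:etatt} follows by dominated convergence.
\end{proof}

Eq.~\eqref{eq:BO} is the regularised form of $u^2+|D|u=x^2+s$, a stationary Benjamin--Ono equation with quadratic forcing. For the Dyck path equation, the same scaling procedure gives the Riccati equation that leads to $\mathrm{Ai}'/\mathrm{Ai}$.

\section{Solution of the limiting equation}\label{sec:BO}

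\begin{proposition}\label{prop:BO}
Let $u$ be as in Lemma \ref{lem:limit}, and put $\sigma=\pi s+\ln4\pi$. For large real $s$,
\[
\int_{\mathbb R}\ddot u\,dx=-\frac\pi2\,\Phi(\sigma).
\]
\end{proposition}

We attach to $u$ a scattering coefficient $a(E)$. Its modulus is fixed by two conservation laws, and its phase at large $E$ contains the integral we want. Let $\mathbb Q$ denote the closed first quadrant of the $x$-plane.

\begin{lemma}\label{lem:U}
The function $U=u^2+iu'$ extends holomorphically to the upper half-plane, with
\begin{equation}\label{eq:U}
U(x)=x^2+s-\tfrac2\pi\ln(-ix)+\mathcal O(|x|^{-1/4}).
\end{equation}
The error bound also holds for two derivatives. The extension is real on the imaginary axis, and $\Imag U\ge0$ in $\mathbb Q$.
\end{lemma}

\begin{proof}
Substitute $x=i\sqrt s\cosh\theta$ with $|\Imag\theta|\le\pi/2$, and set
\[
U(x)=x^2+s-\frac2\pi\theta\coth\theta-\frac1\pi\ln\frac s4+\frac1\pi\int_{\mathbb R}\frac{w'(\xi)}{\xi-x}\,d\xi .
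\]
This is holomorphic, since $\theta\coth\theta$ is even. By Eqs.~\eqref{eq:h} and \eqref{eq:BO}, its boundary value is $u^2+iu'$. By interpolation, every derivative of $w$ is $\mathcal O(|x|^{-1/3})$, which gives Eq.~\eqref{eq:U}. Reality on the imaginary axis follows from the evenness of $w$.

By Eq.~\eqref{eq:U}, $\liminf\Imag U\ge0$ at infinity in $\mathbb Q$. So if $\Imag U$ were negative somewhere in $\mathbb Q$, it would have a negative minimum at a real $x_0>0$, and $u'(x_0)<0$. The inward normal derivative of $\Imag U$ at $x_0$ is $\partial_x\Real U=2uu'<0$, a contradiction.
\end{proof}

For $\Imag E\ge0$, let $Q=U+E$ and consider the equation $g''+Qg=0$ in $\mathbb Q$. Put $W=Q^{-1/4}(Q^{-1/4})''$. The Liouville--Green method \cite{Olver} gives the solution $Q^{-1/4}\exp(i\int\!\sqrt Q)\,\mu$, where
\begin{equation}\label{eq:LG}
\mu(x)=1+\frac1{2i}\int_x^{x+\infty}\Big(1-e^{2i\int_x^\xi\sqrt Q}\Big)W(\xi)\,\mu(\xi)\,d\xi
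\end{equation}
along horizontal rays. The exponential has modulus at most $1$ by Lemma \ref{lem:U}. For $|x|\ge C(1+|E|)^{1/2}$ we have $W=\mathcal O(|x|^{-3})$, so the iteration converges there. By Eq.~\eqref{eq:U}, we can normalise the solution so that, as $x\to\infty$ in $\mathbb Q$,
\begin{equation}\label{eq:Jost}
g\sim\frac{e^{i\vartheta(x)}}{2x},\qquad g'\sim ixg,\qquad\vartheta(x)=\frac{x^2}2+\frac{E+s}2\ln x-\frac{\ln^2x}{2\pi}.
\end{equation}
Continue $g$ to all of $\mathbb Q$, and define
\[
f=ug-ig'\quad(x\ge0),\qquad a(E)=f(0)^2+E\,g(0)^2 .
\]
The function $a$ is holomorphic for $\Imag E>0$ and continuous up to the real axis. Applying Gronwall's inequality on $[0,C(1+|E|)^{1/2}]$ gives $\ln|a|\le C(1+|E|)^{3/2}$.

\begin{lemma}\label{lem:a}
The function $a$ has no zero in $\Imag E\ge0$. For real $E$,
\begin{equation}\label{eq:mod}
|a(E)|^2=1-\tfrac14E\,e^{-\pi(E+s)} .
\end{equation}
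\end{lemma}

\begin{proof}
Let $j=-ig'\bar g$. Along the real axis, $\Real j$ has derivative $-|g|^2\Imag Q\le0$. Along the imaginary axis, $\Imag j$ has the same derivative. By Eq.~\eqref{eq:Jost}, each is positive far out on its axis. Hence $g(0)\ne0$, and $m=-ig'(0)/g(0)$ lies in the open first quadrant. So the bracket in
\begin{equation}\label{eq:am}
a=g(0)^2\big[(u(0)+m)^2+E\big]
\end{equation}
has positive imaginary part, and $a\ne0$.

Now let $E$ be real. Then $\Imag j$ is constant on the imaginary axis. Inserting $\ln x=\ln|x|+i\pi/2$ into Eq.~\eqref{eq:Jost} gives
\begin{equation}\label{eq:flux}
\Imag\big(f(0)\overline{g(0)}\big)=\Imag j(0)=\tfrac14e^{-\pi(E+s)/2}.
\end{equation}
On the real axis, $f'=i(uf+Eg)$ and $g'=i(f-ug)$. So $|f|^2+E|g|^2$ is constant, and it equals $1$ by Eq.~\eqref{eq:Jost}. It remains to use the identity
\[
|f^2+Eg^2|^2=\big(|f|^2+E|g|^2\big)^2-4E\,\big(\Imag f\bar g\big)^2 .\qedhere
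\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BO}]
Let $\nabla$ be a symmetric second difference in $s$, with a small step. We compute $\nabla\arg a(E)$ as $E\to+\infty$ in two ways.

First, Lemma \ref{lem:a} and the growth bound give the Poisson--Nevanlinna formula
\[
\ln a(E)=ic_0+ic_1E+\frac{1+E^2}{2\pi i}\int_{\mathbb R}\frac{\ln|a(\xi)|^2}{(\xi-E)(1+\xi^2)}\,d\xi
\]
with real $c_0,c_1$. Indeed, the real parts of the two sides differ by a harmonic function which vanishes on $\mathbb R$ and is at most $C(1+|E|)^{3/2}$, hence is a multiple of $\Imag E$. By Eq.~\eqref{eq:mod}, $\nabla\ln|a(\xi)|^2$ is a Schwartz function of $\xi$. Thus, for some constants $c_0',c_1'$,
\begin{equation}\label{eq:way1}
\nabla\arg a(E)=c_0'+c_1'E+\frac1{2\pi E}\int_{\mathbb R}\nabla\ln|a(\xi)|^2\,d\xi+o(1/E).
\end{equation}

Second, for large positive $E$ we have $|Q|\asymp x^2+E$ and $|W|\le C(x^2+E)^{-3/2}$ on $[0,\infty)$. So Eq.~\eqref{eq:LG} holds down to $x=0$. The function $v\mapsto E^{3/2}W(\sqrt E\,v)$ converges in $L^1$ to a smooth limit which does not depend on $s$. An integration by parts against this limit shows that the oscillating term in Eq.~\eqref{eq:LG} is $o(1/E)$. Hence $\mu(0)=1+\text{const}/E+o(1/E)$, with a constant independent of $s$. Similarly, since $u'\to1$,
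\[
\int_0^\infty\Big(\Real\sqrt Q-\sqrt{u^2+E}\Big)dx=\frac1{8E}+o(1/E).
\]
We have $m=\mathcal O(\sqrt E)$ and $|g(0)|^2\asymp1/E$. By Eq.~\eqref{eq:flux}, the argument of the bracket in Eq.~\eqref{eq:am} is exponentially small. As $Q(0)>0$ and $\vartheta$ is affine in $s$, we conclude that modulo $2\pi$,
\begin{equation}\label{eq:way2}
\nabla\arg a(E)=-\int_{\mathbb R}\nabla\sqrt{u^2+E}\,dx+o(1/E).
\end{equation}

By Eq.~\eqref{eq:BO}, $\partial_s^2(u^2)=-|D|\ddot u$. Also $\partial_s(u^2)\to1$ as $|x|\to\infty$, by Cauchy's estimate in $s$ applied to $u^2-x^2-s+\frac2\pi\ln|x|=o(1)$. Both $\ddot u$ and $(u^2+E)^{-1/2}$ lie in $H^1(\mathbb R)$, so
\[
\int\partial_s^2\sqrt{u^2+E}\,dx=-\frac12\int\ddot u\,|D|(u^2+E)^{-1/2}dx-\frac14\int\frac{(\partial_su^2)^2}{(u^2+E)^{3/2}}\,dx .
\]
The last integral is $2/E+o(1/E)$. The functions $v\mapsto(1+u(\sqrt E\,v)^2/E)^{-1/2}$ are bounded in $C^2$ and converge uniformly to $(1+v^2)^{-1/2}$. The operator $|D|$ applied to this limit has the value $2/\pi$ at $v=0$. So $E|D|(u^2+E)^{-1/2}$ is bounded and tends to $2/\pi$ for each $x$. Therefore, locally boundedly in $s$,
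\[
-E\int\partial_s^2\sqrt{u^2+E}\,dx\longrightarrow\frac1\pi\int\ddot u\,dx+\frac12 .
\]

Comparing Eqs.~\eqref{eq:way1} and \eqref{eq:way2} shows that $c_1'=0$ and $c_0'\in2\pi\mathbb Z$, and that the coefficients of $1/E$ agree. Let the step of $\nabla$ tend to zero. With $\xi=\pi E$ and $\varrho=\xi e^{-\xi-\sigma}$ we have $|a|^2=1-\varrho$, and so
\[
\frac1\pi\int\ddot u\,dx+\frac12=-\frac12\int_{\mathbb R}\frac{\varrho\,d\xi}{(1-\varrho)^2}=\frac12-\frac12\int_{\mathbb R}\frac{e^{-\xi-\sigma}\,d\xi}{(1-\varrho)^2}.
\]
Here we used $\varrho'=e^{-\xi-\sigma}-\varrho$ and $\int\varrho'(1-\varrho)^{-2}d\xi=1$. The substitution $v=e^{\xi+\sigma}$ turns the last integral into $\Phi(\sigma)$.
\end{proof}

By analyticity in $s$, all subsequential limits in Eq.~\eqref{eq:etatt} coincide. Hence, locally uniformly in the sector $|s|>4M$, $|\arg s|<3\pi/4$,
\begin{equation}\label{eq:108}
\epsilon\,\eta_{tt}\longrightarrow108\,\Phi(\sigma),\qquad\sigma=\pi s+\ln4\pi .
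\end{equation}

\section{Asymptotics of $P(y,q)$}\label{sec:asy}

It remains to invert $\eta(t)$. Let $\mathcal D'$ be the part of $\mathcal D$ with $|\arg\delta|\le2\pi/3$ and $2M\hbar\le\rho\le\rho_0/2$. Fix a real $s_0$ that is large compared with $M$. Let $\sigma_0$, $\delta_0$, $t_0$ and $\eta_0$ be the corresponding values of $\sigma$, $\delta$, $t$ and $\eta$.

\begin{lemma}\label{lem:eta}
Uniformly in $\mathcal D'$,
\begin{equation}\label{eq:etat}
\eta_t=\frac{3\sqrt3}\pi\ln\frac1\rho+\mathcal O(1),\qquad\eta_{tt}=\mathcal O(\rho^{-1}),\qquad\eta_{ttt}=\mathcal O(\rho^{-2}).
\end{equation}
Moreover, there is a real constant $B$ such that
\begin{equation}\label{eq:eta0}
\eta_0=y_c+\frac{\epsilon\ell}{4\pi^2}\Big(\frac\ell2+B-\sigma_0+o(1)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The last two bounds in Eq.~\eqref{eq:etat} follow from Eq.~\eqref{eq:bounds} and Cauchy's estimate. The same two facts give
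\[
|\chi_{\tau\tau}|\le C\min\big(\hbar^{3/4}\rho^{-9/4},\ \rho^{-1/2}\omega^{-2}\big),\qquad\av{|\chi_{\tau\tau}|}\le C\rho^{-1}(\hbar/\rho)^{3/8}.
\]
Integrating inwards from $\rho=\rho_0/2$ yields $\eta_t-\eta^0_\tau=\mathcal O(1)$, and Eq.~\eqref{eq:log} gives the first claim.

Now take $s=s_0$. By Eq.~\eqref{eq:chi},
\[
Y\chi-\Pi(\tilde Z\,\Pi\chi)=R+\mathcal O(\hbar^{3/2}/\omega).
\]
Multiply by $\psi=\cos k/\Delta$ and average; the error term contributes $\mathcal O(\epsilon)$. In $L^2$, the function $\Pi(\tilde Z\,\Pi\psi)-Z\psi$ is $\mathcal O(\epsilon^{1/4})$, because $\psi'$ is $\mathcal O(\epsilon^{-3/4})$. In the same norm $\chi$ is $\mathcal O(\epsilon^{3/4}\ell^{1/2})$. As $\Pi$ is symmetric, we get
\[
\eta_0=\eta^0(\tau)+\av{\psi R}+o(\epsilon\ell).
\]
By Eq.~\eqref{eq:log}, $\eta^0(\tau)=y_c+(\text{const}+o(1))\epsilon\ell$.

Insert Eq.~\eqref{eq:R} into $\av{\psi R}$. The terms $r$ and $\mathcal O(\epsilon^{3/2})$ contribute $o(\epsilon\ell)$. The functions $\psi(\beta-6)$, $\psi-\sqrt3(k^2+4\delta)^{-1/2}$ and $h(k/\sqrt\hbar;s_0)/\ell$ are bounded and converge for $k\ne0$. So, up to $(\text{const}+o(1))\epsilon\ell$, the mean $\av{\psi R}$ equals
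\[
\frac{\sqrt3\,\hbar}{4\pi}\int_0^{\pi/\sqrt\hbar}\frac{h(x;s_0)}{\sqrt{x^2+s_0}}\,dx=\frac{\sqrt3\,\hbar}{4\pi^2}\ln^2\frac\pi{\sqrt\hbar}+\mathcal O(\epsilon).
\]
The leading term is $\epsilon\ell^2/(8\pi^2)$, which proves Eq.~\eqref{eq:eta0}.
\end{proof}

In the next lemma, primes denote derivatives with respect to $\eta=y/\sqrt q$.

\begin{lemma}\label{lem:V}
For small $\epsilon$, the series $V(\eta)$ is analytic on $|\eta|\le\eta_0$. On this disc $V$, $V'$ and $V''$ are uniformly bounded, and
\begin{equation}\label{eq:dom}
\epsilon^2\ell^4\,|V''''|\le C\big(1+|\eta-\eta_0|/(\epsilon\ell)\big)^{-3/2}.
\end{equation}
If $\eta$ lies in the disc and $(\eta_0-\eta)/(y_c\kappa\epsilon\ell)\to\sigma-\sigma_0$, then
\begin{equation}\label{eq:window}
\kappa\epsilon\ell^3\,V'''\to-A_0\Phi(\sigma),\qquad y_c\kappa^2\epsilon^2\ell^4\,V''''\to A_0\Phi'(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
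By Proposition \ref{prop:uniform} and Eq.~\eqref{eq:etat}, $\eta_t>0$ on $[0,t_0]$. So $t$ and $V$ are analytic along $[0,\eta_0]$, and by Pringsheim's theorem $P$ converges on a slightly larger disc.

At $\eta_0$ we have $t\to\frac16$ and $V\to V_c$. Hence the values of $P$ and $S$ there tend to their values at $(y_c,1)$. Both series have non-negative coefficients, which converge individually. It follows that $V(\eta_0\zeta)$ and $t(\eta_0\zeta)$ converge, uniformly for $|\zeta|\le1$, to the functions of Lemma \ref{lem:disc} at $y_c\zeta$.

Fix a small $r_1>0$. For $|\eta-\eta_0|\ge r_1$, the value $t(\eta)$ stays in a fixed compact subset of $\Omega$, by Lemma \ref{lem:disc}. The identity $\eta(t(\eta))=\eta$ persists there by analytic continuation, and $|\eta_t|$ is bounded below. So each derivative of $t$ is bounded, and by Eq.~\eqref{eq:V} so is each derivative of $V$. This gives Eq.~\eqref{eq:dom} in that region.

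For $|\eta-\eta_0|\le r_1$, solve $t'=1/\eta_t$ along the segment from $\eta_0$ to $\eta$. We have $|\arg(\eta_0-\eta)|\le\pi/2$, and $|\arg\eta_t|\le\pi/24$ when $\rho$ is small. So $|\arg(\delta-\delta_0)|\le13\pi/24$, and the solution stays in $\mathcal D'$, with $\rho\asymp\delta_0+|\delta-\delta_0|$. Since $|\eta_t|\le C\ell$, we obtain $\rho/\epsilon\ge c(1+|\eta-\eta_0|/(\epsilon\ell))$. By Eqs.~\eqref{eq:V} and \eqref{eq:etat}, $V'$ and $V''$ are bounded, and
\[
V'''=-6V\frac{\eta_{tt}}{\eta_t^3}+\mathcal O(1),\qquad|V''''|\le\frac C{\rho^2\ln^4(1/\rho)}\le\frac C{\epsilon^2\ell^4}\Big(\frac\rho\epsilon\Big)^{-3/2}.
\]
This proves Eq.~\eqref{eq:dom}. For bounded $s$ we have $\eta_t\sim3\sqrt3\,\ell/\pi$, that is, $d\eta/d\sigma\sim-y_c\kappa\epsilon\ell$. Eq.~\eqref{eq:window} now follows from Eq.~\eqref{eq:108} and its derivative, since $8\pi^3\kappa V_c/\sqrt3=A_0$.
\end{proof}

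\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $y/\eta=1+\mathcal O(\epsilon)$, and $(y\partial_y)^3P=-(1+o(1))V'''+\mathcal O(1)$ near $y_c$. So (i) follows from Eqs.~\eqref{eq:eta0} and \eqref{eq:window}.

For (ii), note that $[\eta^{n+3}]V=-q^{(n+1)/2}p_n(q)$ and that $q^n\to1$. Apply Cauchy's formula to $V''''$ on the circle $\eta=\eta_0e^{-i\kappa\epsilon\ell v}$. Eq.~\eqref{eq:dom} justifies dominated convergence, and we find
\begin{align*}
n^4p_n(q)\,\eta_0^{\,n}&\sim-\frac{A_0}{\kappa\epsilon\ell^3}\,\frac1{2\pi}\int_{\mathbb R}\Phi'(\sigma_0+iv)\,e^{i\lambda v}dv\\
&=\frac{A_0\,n}{\ell^2}\,e^{-\sigma_0\lambda}\,\Gamma(1+\lambda)\,\lambda^{-\lambda},
\end{align*}
by Eq.~\eqref{eq:Phi} and Laplace inversion. By Eq.~\eqref{eq:eta0}, $\eta_0^{\,n}\sim y_c^n\,e^{\lambda(\ell/2+B-\sigma_0)}$. Since $\ell\sim\ln n$, division by the formula of Proposition \ref{prop:count} gives (ii).

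For (iii), the bound $y_c(q)\ge\sqrt q\,\eta_0$ gives one inequality. For the other, note that every fusene has at least six boundary edges with two convex ends, hence on average at least one facing in each direction. Gluing two fusenes of perimeter $2n$ along such edges gives one of perimeter $2(2n-1)$, and each result arises at most $n$ times. So $p_{2n-1}(q)\ge p_n(q)^2/n$. Iterating gives $y_c(q)^{n-1}\le2n/p_n(q)$. With (ii), for every $\lambda>0$,
\[
\ln\big(y_c(q)/y_c\big)\le\kappa\epsilon\ell^2\big(\tfrac12+4/\lambda+o(1)\big).
\]
Letting $\lambda\to\infty$ proves (iii).

Finally, fix $z>0$ and take $\epsilon=z/(\kappa n\ln n)$ in (ii). Then $\lambda\to z$ and
\[
\lambda\ell/2=z\big(\tfrac12\ln n+\ln\ln n+\ln\kappa-\ln z\big)+o(1).
\]
The term $-z\ln z$ cancels the factor $\lambda^{-\lambda}$. Hence the random variable $X_n$ in Eq.~\eqref{eq:Gumbel} satisfies $\mathbb E\,e^{-zX_n}\to\Gamma(1+z)$ for every $z>0$. This is the Laplace transform of the Gumbel law, and convergence of Laplace transforms on an open interval implies convergence in distribution \cite{MRS}.
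\end{proof}

\begin{thebibliography}{99}\small
\bibitem{LSF} S.~Leibler, R.~R.~P. Singh and M.~E. Fisher, ``Thermodynamic behavior of two-dimensional vesicles,'' \emph{Phys. Rev. Lett.} 59, 1989 (1987).
\bibitem{FGW} M.~E. Fisher, A.~J. Guttmann and S.~G. Whittington, ``Two-dimensional lattice vesicles and polygons,'' \emph{J. Phys. A} 24, 3095 (1991).
\bibitem{RGJ} C.~Richard, A.~J. Guttmann and I.~Jensen, ``Scaling function and universal amplitude combinations for self-avoiding polygons,'' \emph{J. Phys. A} 34, L495 (2001).
\bibitem{Cardy} J.~Cardy, ``Exact scaling functions for self-avoiding loops and branched polymers,'' \emph{J. Phys. A} 34, L665 (2001).
\bibitem{Prellberg} T.~Prellberg, ``Uniform $q$-series asymptotics for staircase polygons,'' \emph{J. Phys. A} 28, 1289 (1995).
\bibitem{HOP} N.~Haug, A.~Olde Daalhuis and T.~Prellberg, ``Higher-order Airy scaling in deformed Dyck paths,'' \emph{J. Stat. Phys.} 166, 1193 (2017).
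\bibitem{HP} N.~Haug and T.~Prellberg, ``Multicritical scaling in a lattice model of vesicles,'' arXiv:1807.10043.
\bibitem{HR} F.~Harary and R.~C. Read, ``The enumeration of tree-like polyhexes,'' \emph{Proc. Edinburgh Math. Soc.} 17, 1 (1970).
\bibitem{BCH} G.~Brinkmann, G.~Caporossi and P.~Hansen, ``A constructive enumeration of fusenes and benzenoids,'' \emph{J. Algorithms} 45, 155 (2002).
\bibitem{Ferrari} F.~Ferrari, ``Random disks of constant curvature: the lattice story,'' arXiv preprint (2024).
\bibitem{Budd} T.~Budd, ``Discrete flat disks: rigid quadrangulations,'' arXiv preprint (2025).
\bibitem{BME} M.~Bousquet-M\'elou and A.~Elvey Price, ``The generating function of planar Eulerian orientations,'' \emph{J. Combin. Theory Ser. A} 172, 105183 (2020).
\bibitem{AT} C.~J. Amick and J.~F. Toland, ``Uniqueness and related analytic properties for the Benjamin--Ono equation,'' \emph{Acta Math.} 167, 107 (1991).
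\bibitem{FO} P.~Flajolet and A.~Odlyzko, ``Singularity analysis of generating functions,'' \emph{SIAM J. Discrete Math.} 3, 216 (1990).
\bibitem{DCS} H.~Duminil-Copin and S.~Smirnov, ``The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$,'' \emph{Ann. of Math.} 175, 1653 (2012).
\bibitem{Olver} F.~W.~J. Olver, \emph{Asymptotics and Special Functions}, ch.~6, Academic Press (1974).
\bibitem{MRS} A.~Mukherjea, M.~Rao and S.~Suen, ``A note on moment generating functions,'' \emph{Statist. Probab. Lett.} 76, 1185 (2006).
\end{thebibliography}

\end{document}
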